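# Every group law forces solubility at almost all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $w$ be any nontrivial group word. We prove that the finite groups satisfying the law $w=1$ have bounded derived length, provided their orders avoid a finite set of primes depending only on $w$. We also prove that every residually torsion-free nilpotent group satisfying a nontrivial law is soluble. For all but finitely many primes, this settles Wilson's problem on $p$-length and the problem on words whose values are Engel. It also gives a theorem on coprime actions whose centralizers satisfy an arbitrary law.

## 1. Introduction

Acciarri and da Silveira [AdS] study coprime actions in which a term of the lower central or derived series of each centralizer consists of Engel elements. Their work belongs to a programme, going back to the restricted Burnside problem, which asks what a law says about a finite group. The results of this programme usually concern particular words. Here we treat all words at once.

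**Theorem A.** *For every nontrivial word $w$ there are integers $d(w)$ and $p(w)\ge2$ with the following property. If a finite group $G$ satisfies $w=1$ and every prime divisor of $|G|$ exceeds $p(w)$, then $G$ is soluble of derived length at most $d(w)$.*

**Theorem B.** *For every nontrivial word $w$ there is $k(w)$ such that every torsion-free nilpotent group satisfying $w=1$ has derived length at most $k(w)$. Hence the same bound holds for torsion-free locally nilpotent groups and for residually torsion-free nilpotent groups.*

Neither theorem restricts the rank or the number of generators. Some primes must be excluded in Theorem A, because finite groups of a fixed prime exponent $p\ge5$ have unbounded derived length [Ra]. There are even two-generator residually-$p$ groups that satisfy a law and are not virtually soluble [CM]. We obtain no information at the excluded primes, and our constants are not explicit.

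### Previous results

For an arbitrary law, Fumagalli, Leinen and Puglisi [FLP] bound the nonsoluble length of a finite group. Leinen and Puglisi [LP] bound the Fitting height of a finite soluble group by $5|w|$. These invariants give no information about $p$-groups.

The derived length of a finite soluble group was known to be bounded in terms of a law *and the rank* [AF, Theorem 3.3]. Bounds independent of the rank were known for special laws. The main examples are Engel laws, by Zelmanov [Z2, Z3], and the laws implying virtual nilpotence, by Burns and Medvedev [BM]. To my knowledge, Theorems A and B are new.

### Consequences

**Corollary 1.** *Let an elementary abelian group $A$ of order $q^r$, with $r\ge2^{d(w)}+1$, act on a finite $q'$-group $G$ whose prime divisors all exceed $p(w)$. If $C_G(a)$ satisfies $w=1$ for every $1\ne a\in A$, then $G^{(d(w))}=1$.*

**Corollary 2.** *Let $v$ be any nontrivial word and let $n\ge1$. There is a finite set of primes $\pi=\pi(v,n)$ with the following property. If $G$ is residually a finite $\pi'$-group and all $v$-values are $n$-Engel in $G$, then $G$ is soluble and $v(G)$ is locally nilpotent.*

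Local nilpotency of $v(G)$ was known, with no restriction on primes, for special words such as powers of multilinear commutators [BSTT]; see also [DMS].

**Corollary 3.** *If $p>p(w)$, then every finite $p$-soluble group whose Sylow $p$-subgroups satisfy $w=1$ has $p$-length at most $d(w)$.*

Thus Wilson's Problem 9.68 in the Kourovka Notebook has a positive answer for every proper variety and all but finitely many primes. Earlier answers concerned particular varieties [HH, KS1, KS2].

### Method and quoted results

Sections 2–5 prove a solubility criterion for varieties of Lie algebras, Theorem C. Section 6 deduces Theorem B by induction on $|w|$. Sections 7 and 8 pass to finite groups. This needs a separate argument, since the derived length of a $p$-group is not controlled by that of its graded Lie ring.

Besides textbook facts and the Feit–Thompson theorem, the proofs of the theorems use the following results.

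* **(Z1)** A Lie algebra of characteristic zero that satisfies a polynomial identity, and in which every $\operatorname{ad}x$ is algebraic, is locally finite-dimensional [Z1].
* **(Z2)** An $n$-Engel Lie algebra of characteristic zero is nilpotent [Z2].
* **(G)** Gallai's theorem [GRS]. Given $D$, $n_0$ and a number of colours, there is $\mu_0$ such that every colouring of $\mathbb Z^D$ is constant on some set $\mathbf n+\mu\{-n_0,\dots,n_0\}^D$ with $1\le\mu\le\mu_0$.

## 2. Identities with a derivation

Lie algebras are over $\mathbb Q$ unless stated otherwise. We write $yx=[y,x]$, so that $L$ is a right $U(L)$-module. The ideal generated by $a$ is $\operatorname{id}(a)$. Put $\delta_0=y_1$, and let $\delta_{j+1}$ be the bracket of two copies of $\delta_j$ in disjoint variables.

For a finite set $X$ of variables, let $\operatorname{Lie}(X)$ be the space of multilinear Lie polynomials in $X$, and put
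$$P(X)=\operatorname{Lie}(X)\otimes\mathbb Q[t_y:y\in X].$$
We read $\phi(y_1,\dots,y_n)\,t_{y_1}^{\gamma_1}\cdots t_{y_n}^{\gamma_n}$ as $\phi(y_1D^{\gamma_1},\dots,y_nD^{\gamma_n})$, where $D$ is a derivation. Thus $[\phi p,\psi q]=[\phi,\psi]pq$ for disjoint sets of variables. By the Leibniz rule, substituting an element of $P(Y)$ for a variable $z$ replaces $t_z$ by $\sum_{y\in Y}t_y$.

A *T-ideal* is a family of $\mathbb Q[t]$-submodules of the $P(X)$ that is closed under renaming variables, under substitution, and under bracketing with arbitrary elements. In these operations the sets of variables are always disjoint.

For a variety $\mathfrak V$, let $I(\mathfrak V)$ be the T-ideal of expressions that vanish on every $L\in\mathfrak V$ for every $D=\operatorname{ad}x$, $x\in L$. Rescaling $x$ shows that it is homogeneous for the total degree in $t$.

Call a polynomial *split* if it is a product, possibly empty, of nonzero rational linear forms.

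**Theorem C.** *Let $\mathfrak V$ be a variety of Lie algebras with $\mathfrak{sl}_2(\mathbb Q)\notin\mathfrak V$. If $\delta_ks\in I(\mathfrak V)$ for some $k$ and some split $s$, then $\mathfrak V$ is soluble.*

The first step moves the derivation from the entries of $\delta_k$ to arbitrary variables inside them.

**Proposition 2.1.** *Let a T-ideal $I$ contain $\delta_ks$ with $s$ split. There is $e$ with the following property, where $n=2^e$. If $\phi_1,\dots,\phi_n$ are multilinear Lie polynomials in disjoint variables, and $y_i$ is a variable of $\phi_i$, then*
$$\delta_e(\phi_1,\dots,\phi_n)\,q(t_{y_1},\dots,t_{y_n})\in I$$
*for some nonzero polynomial $q$.*

### Specialization

Fix a T-ideal $I$ and a function $\lambda:X\to\mathbb C$. Say that $f\in\operatorname{Lie}(X')$, where $X'\subseteq X$, *vanishes at $\lambda$* if $fp\in I$ for some polynomial $p$ with $p(\lambda)\ne0$. These elements, together with the monomials having a repeated variable, span an ideal of the free Lie algebra on $X$. Let $L_\lambda$ be the quotient. It is graded by giving $y\in X$ the *weight* $\lambda(y)$. A multilinear $f$ is zero in $L_\lambda$ exactly when it vanishes at $\lambda$.

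We need three facts.

**(S1)** Suppose $\phi p\in I$, where $\phi$ is a multilinear Lie polynomial. If $p$ is nonzero at the weights of the monomials $g_1,\dots,g_m$, then $\phi(g_1,\dots,g_m)=0$ in $L_\lambda$.

This follows by substitution.

**(S2)** Let $f\in\operatorname{Lie}(X)$ and $Y\subseteq X$. Suppose $f$ vanishes at every $\lambda$ for which the $\lambda(y)$, $y\in Y$, are algebraically independent. Then $fq\in I$ for some nonzero $q\in\mathbb Q[t_y:y\in Y]$.

Otherwise the ideal $\{p:fp\in I\}$ lies in a prime $\mathfrak p$ that meets $\mathbb Q[t_y:y\in Y]$ only in $0$. An embedding of $\mathbb Q[t]/\mathfrak p$ in $\mathbb C$ then gives a $\lambda$ contradicting the hypothesis.

**(S3)** For a $\mathbb Q$-subspace $W\subseteq\mathbb C$, let $M_W$ be the span of the monomials of weight outside $W$. Let $J_W$ be the subalgebra it generates. Then $J_W$ is an ideal, and $[J_W,L_\lambda]=[M_W,L_\lambda]$.

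Indeed, monomials of weight in $W$ normalize $M_W$, and the other monomials lie in it. By the Jacobi identity, the elements $a$ with $[a,L_\lambda]\subseteq[M_W,L_\lambda]$ form a subalgebra.

### The main case

Put $\beta_e=\delta_e([y_1,z_1],\dots,[y_{2^e},z_{2^e}])$.

**Lemma 2.2.** *Under the hypothesis of Proposition 2.1, $I$ contains $\beta_e\,q(t_{y_1},\dots,t_{y_{2^e}})$ for some $e$ and some $q\neq0$.*

*Proof.* Suppose not. By Zorn's lemma, enlarge $I$ to a T-ideal maximal with respect to containing no such element. The bracket of two copies of $\beta_eq$ has the form $\beta_{e+1}q'$. Hence:

$$\text{if a T-ideal } Z\supseteq I \text{ satisfies } [Z,Z]\subseteq I,\text{ then } Z=I.\tag{2.1}$$

For a set $Y$ of variables, call $f$ *$Y$-null* if $fs\in I$ for some product $s$ of linear forms, each of which involves some $t_y$ with $y\in Y$. Sums of $Y$-null elements are $Y$-null, and so are their brackets with other elements. Suppose we make a substitution in which each $y\in Y$ is replaced by an expression containing a variable from $Y'$. Then a $Y$-null element becomes $Y'$-null.

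Let $Z_j$ consist of those $c$ for which $[c,\delta_j(Y)]$ is $Y$-null, where $Y$ is a set of $2^j$ new variables. It contains $I$ and is closed under substitution. It is also closed under brackets, since
$$[[c,b],\delta_j]=[[c,\delta_j],b]+[c,[b,\delta_j]]$$
and $[b,\delta_j]$ is a sum of substitution instances of $\delta_j$. So $Z_j$ is a T-ideal. We show that $Z_j=I$ for all $j$.

*The case $j=0$.* If $Z_0\neq I$, then $Z_0$ contains some $\beta_eq$. Give weights to the variables of $\beta_{e+3}$, with those of the $y_i$ algebraically independent. Let $c$ be the first copy of $\beta_e$ inside $\beta_{e+3}$, and let $W$ be the span of the weights of its $2^{e+1}$ variables.

By (S1), $c$ centralizes $M_W$. Hence $\operatorname{id}(c)$ centralizes $J_W$. The first half of $\beta_{e+3}$ lies in $\operatorname{id}(c)$. The second half involves $2^{e+2}$ of the $y_i$. One of these has weight outside $W$, so the second half lies in $J_W$. Thus $\beta_{e+3}=0$ in $L_\lambda$, and (S2) contradicts the choice of $I$.

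*The inductive step.* Assume $Z_{j-1}=I$, and take $c,c'\in Z_j$. Let $v_1,v_2,v_3$ be copies of $\delta_{j-1}$ in new disjoint sets of variables $Y_1,Y_2,Y_3$, with union $Y$. Write $\equiv$ for congruence modulo $Y$-null elements.

Let $V$ be spanned by the values of $\delta_{j-1}$ in which every entry involves a variable from $Y$. It is closed under brackets with arbitrary elements. For $u,v\in V$ we have $[u,v]c\equiv0$. So for $u,v,v'\in V$,
$$[uc,v]\equiv-[u,vc],\qquad [[u,v],v'c]\equiv-[[u,v]c,v']\equiv0 .$$
The same holds for $c'$. Therefore
$$-[[v_1cc',v_2],v_3]\equiv[[v_1c,v_2c'],v_3]=[[v_1c,v_3],v_2c']+[v_1c,[v_2c',v_3]]\equiv0 .$$

Interchange $c$ and $c'$, and subtract. With $b=[c,c']$, we find that $[[[b,v_1],v_2],v_3]$ is $Y$-null. Group the linear factors that annihilate it as $s_1s_2s_3$, putting a factor in $s_i$ if $Y_i$ is the last of the three sets that it involves. Then
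$$\big[\big[[b,v_1]s_1,\,v_2\big]s_2,\,v_3\big]s_3\in I .$$
Three applications of $Z_{j-1}=I$ give $b\in I$. By (2.1), $Z_j=I$.

*Conclusion.* We claim that $\delta_js\notin I$ for all $j$ and all split $s$. If $yt_y^N\in I$, then $Z_0$ is everything, which is false. For the inductive step, write
$$\delta_{j+1}s=[\delta_js_1,\delta_j(Y)]s_2,$$
where $s_2$ collects the factors involving $Y$. If this lies in $I$, then $\delta_js_1\in Z_j=I$. This proves the claim, which contradicts the hypothesis. ∎

*Proof of Proposition 2.1.* Take $e$ from Lemma 2.2 and put $n=2^e$. We show that $e+1$ works. By (S2), it suffices to prove that $\delta_{e+1}(\phi_1,\dots,\phi_{2n})=0$ in $L_\lambda$ whenever the $\lambda(y_i)$ are algebraically independent.

Suppose this fails. Then $\delta_e(u_1,\dots,u_n)\neq0$ for some $u_i\in[\operatorname{id}(b_i),L_\lambda]$, where the monomials $b_i=y_{2i-1}$ have algebraically independent weights.

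For $i=1,\dots,n$ in turn, let $W$ be the algebraic closure in $\mathbb C$ of the field generated by the weights of the current $b_l$, $l\ne i$. Then $b_i\in M_W$, so $u_i\in[M_W,L_\lambda]$ by (S3). Keeping $\delta_e(u_1,\dots,u_n)$ nonzero, we may therefore replace $u_i$ by a bracket $[b_i',z_i]$ of monomials with $b_i'$ of weight outside $W$. Replace $b_i$ by $b_i'$. The weights remain algebraically independent.

At the end, $\delta_e([b_1,z_1],\dots,[b_n,z_n])\neq0$. This contradicts Lemma 2.2 and (S1). ∎

## 3. From short words to all words

Until the end of Section 5, $\mathfrak V$ satisfies the hypotheses of Theorem C. Fix $e$ as in Proposition 2.1 for $I(\mathfrak V)$, and put $n=2^e$ and $\delta=\delta_e$. The next lemma is in the spirit of Kostrikin's thick sandwiches [Ko].

**Lemma 3.1.** *For each multilinear Lie polynomial $\psi$ in $m$ variables there is $r$ with the following property. Let $L\in\mathfrak V$, and view $\psi$ as a map $L^{\otimes m}\to L$. Let $U=U(L)^{\otimes m}$, with filtration $U_j$ by total degree. Put*
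$$K=\{\theta\in L^{\otimes m}:\psi(\theta U_r)=0\}.$$
*Then $\psi(KU)$ is a soluble ideal of derived length at most $e$.*

*Proof.* It is clearly an ideal. We first choose $r$.

Apply Proposition 2.1 to $n$ copies of $\psi$. There are finitely many ways to choose one variable from each copy. Taking a product, we obtain one nonzero homogeneous polynomial $q=\sum c_\gamma t^\gamma$ that works for every choice. Let $t^\alpha$ be its lexicographically largest monomial.

There is an integer $a$ such that, for every vector space $E$ and all $b_1,\dots,b_n\in E$,
$$b_1^a\otimes\dots\otimes b_n^a\ \text{ lies in the ideal }\ \big(b^{\alpha_1}\otimes\dots\otimes b^{\alpha_n}: b\in E\big)\ \text{ of }\ S(E)^{\otimes n}.\tag{3.1}$$
It suffices to check this when the $b_i$ form a basis of $E$. A common complex zero $(\xi_1,\dots,\xi_n)$ of the ideal satisfies $\prod_i\xi_i(b)^{\alpha_i}=0$ for all $b$, so some $\xi_i$ is zero. The Nullstellensatz now gives (3.1). Put $r=ma$.

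Suppose that, for some $\theta_1,\dots,\theta_n\in K$, the function
$$\Psi(u_1,\dots,u_n)=\delta\big(\psi(\theta_1u_1),\dots,\psi(\theta_nu_n)\big)$$
is nonzero on $U_{d_1}\times\dots\times U_{d_n}$. Choose $(d_1,\dots,d_n)$ lexicographically least. Then every $d_i>r$. Moreover, on this product $\Psi$ depends only on the classes of the $u_i$ in $U_{d_i}/U_{d_i-1}\subseteq S(L)^{\otimes m}$.

A monomial of degree $d_i$ has degree at least $a$ in one tensor factor, and $S^a(L)$ is spanned by powers. So $\Psi$ is nonzero on some tuple $u_i=u_i'b_i^a$, where $u_i'\in U_{d_i-a}$ and $b_i\in L$ acts on a single tensor factor $l_i$.

Now take any $b\in L$ and $u_i''\in U_{d_i-\alpha_i}$. Let $b$ act on the factor $l_i$ in the $i$th argument. The choice of $q$ gives
$$\sum_\gamma c_\gamma\Psi(u_1''b^{\gamma_1},\dots,u_n''b^{\gamma_n})=0 .$$
The terms with $\gamma\ne\alpha$ vanish by minimality. Hence so does the term with $\gamma=\alpha$. By (3.1), $\Psi(u_1'b_1^a,\dots,u_n'b_n^a)=0$, a contradiction. ∎

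Let $\Lambda$ be the Grassmann algebra on countably many generators. A Lie superalgebra $L=L_0\oplus L_1$ *belongs to $\mathfrak V$* if its Grassmann envelope $L_0\otimes\Lambda_0+L_1\otimes\Lambda_1$ does. This class is closed under subalgebras, quotients, extension of scalars and $L\mapsto L\otimes\Lambda$. Ideals of superalgebras are always graded. A *word* is a product of homogeneous elements.

**Lemma 3.2.** *Let $\psi$ and $r$ be as above, and let $L$ be a superalgebra in $\mathfrak V$. Let $\theta\in L_{\epsilon_1}\otimes\dots\otimes L_{\epsilon_m}$, where $\epsilon_l\in\{0,1\}$. Suppose $\psi(\theta u)=0$ for all $m$-tuples $u$ of words of total length at most $r$. Then the elements $\psi(\theta u)$, for arbitrary $u$, span a soluble ideal.*

*Proof.* Multiplying the tensor factors of $\theta$ by Grassmann monomials of matching parities gives an element of the space $K$ for the Grassmann envelope. Apply Lemma 3.1, using disjoint Grassmann monomials for the different copies of $\theta$ and for the letters of the words. Only overall signs arise. ∎

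## 4. A prime superalgebra with algebraic even elements

Let $\mathcal F$ be the free superalgebra of $\mathfrak V$ on countably many even and countably many odd generators. The next lemma adapts the symmetrization argument in Zelmanov's proof of (Z2).

**Lemma 4.1.** *Let $f(b_1,\dots,b_m)$ be a Lie monomial, multilinear in the $b_l$, which may also contain fixed homogeneous elements of $\mathcal F$. If every value of $f$ on homogeneous elements generates a soluble ideal, then all these values together generate a soluble ideal.*

*Proof.* Call a generator *new* if it does not occur in the fixed elements. Up to automorphisms, there are finitely many values of $f$ on distinct new generators. Let $h$ bound the derived lengths of the ideals they generate. We use two observations.

(i) *If at least $(E+2)^h$ entries of $\delta_E$ lie in an ideal $J$, then the value lies in $J^{(h)}$.* This is clear if $h=0$ or $E=0$. Otherwise, either one half has at least $(E+1)^h$ such entries, or both halves have at least $(E+1)^{h-1}$. So induction applies.

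(ii) *Let $\Phi\ne0$ be a vector in a $\mathbb QS_N$-module, where $N\ge R^2$. Then some symmetrizer or antisymmetrizer on $R$ letters does not annihilate $\Phi$.* Otherwise they would all annihilate the module generated by $\Phi$. But every Young diagram with $N$ boxes has a row or column of length at least $R$.

Choose $E$ such that $N=2^E\ge R^{2^m}$, where $R=(E+2)^h$. It suffices to show that
$$\Phi=\delta_E\big(f(b_{11},\dots,b_{1m})u_1,\ \dots,\ f(b_{N1},\dots,b_{Nm})u_N\big)=0$$
when the $b_{il}$ and the letters of the words $u_i$ are distinct new even generators. Arbitrary homogeneous substitutions then follow by applying homomorphisms $\mathcal F\to\mathcal F\otimes\Lambda$.

Suppose $\Phi\neq0$. Apply (ii) successively for $l=1,\dots,m$, each time permuting the $b_{il}$ within the set of indices $i$ just obtained. This gives a set $A$ of $R$ indices with $\varepsilon_1\cdots\varepsilon_m\Phi\ne0$, where $\varepsilon_l$ symmetrizes or antisymmetrizes the $b_{il}$, $i\in A$.

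Replace all the $b_{il}$ with $i\in A$ by one new generator $\xi_l$, which is even if $\varepsilon_l$ symmetrizes and odd otherwise. By (i), the result is zero. Now substitute $\xi_l\mapsto\sum_{i\in A}b_{il}\otimes g_{il}$, where the $g_{il}$ are disjoint nonconstant Grassmann monomials of the appropriate parity. The coefficient of $\prod g_{il}$ is $\pm\varepsilon_1\cdots\varepsilon_m\Phi$, a contradiction. ∎

A nonzero superalgebra is *prime* if the bracket of any two nonzero ideals is nonzero. It then has no nonzero soluble ideals.

**Lemma 4.2.** *If $\mathfrak V$ is not soluble, then some prime superalgebra belongs to $\mathfrak V$.*

*Proof.* Call a homogeneous $a\in\mathcal F$ *large* if $\operatorname{id}(a)$ is not soluble. Large elements exist, by Lemma 4.1 with $f=b_1$.

Let $a$ be large, and take $r$ from Lemma 3.1 for $\psi=[y_1,y_2]$. Let $J$ be the ideal generated by all $[au,au']$, where $u,u'$ are words of total length at most $r$. By Lemma 3.2, $\operatorname{id}(a)$ is soluble modulo $J$. So $J$ is not soluble. It is a finite sum of ideals of the kind considered in Lemma 4.1. Therefore $[\operatorname{id}(a),\operatorname{id}(a)]$ contains a large element.

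We obtain nonzero elements $a_0,a_1,\dots$ with $a_{i+1}\in[\operatorname{id}(a_i),\operatorname{id}(a_i)]$. Choose an ideal $P$ maximal with respect to containing no $a_i$. Every larger ideal contains almost all the $a_i$, so $\mathcal F/P$ is prime. ∎

We next pass to the central closure, following Erickson, Martindale and Osborn [EMO]. We include the construction because we need it for superalgebras.

**Lemma 4.3.** *A prime superalgebra $L$ in $\mathfrak V$ embeds in a prime superalgebra $Q$ in $\mathfrak V$, defined over a field $C$, with the following property. Suppose $y_0,\dots,y_s\in Q$ have equal parity, and every $\rho\in U(Q)$ annihilating $y_0,\dots,y_{s-1}$ also annihilates $y_s$. Then $y_s\in\sum_{i<s}Cy_i$.*

*Proof.* Consider the homogeneous linear maps from nonzero ideals of $L$ to $L$ under which the preimage of every nonzero ideal contains a nonzero ideal. Identify two such maps if they agree on a nonzero ideal. The resulting germs span an associative superalgebra, in which $L$ embeds by $a\mapsto[a,\cdot\,]$.

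Let $C$ consist of the germs of even $L$-module homomorphisms $c:J\to L$. These have the required property, since $c[J,J']\subseteq J'$. A nonzero $c$ is injective, since $[\ker c,\operatorname{im}c]=0$, and so its germ is invertible. Also $cc'[a,b]=[ca,c'b]=c'c[a,b]$ for $a,b$ in a small enough ideal. Thus $C$ is a field commuting with $L$. The superalgebra $Q=CL$ is a quotient of $C\otimes L$, so it belongs to $\mathfrak V$.

For homogeneous $f\in Q$ and $a$ in a small enough ideal of $L$, we have $[f,a]=f(a)\in L$. Hence every nonzero ideal of $Q$ meets $L$, and $Q$ is prime.

Let $\varphi$ be an even $Q$-module homomorphism from a nonzero ideal $J$ of $Q$ to $Q$. By the preceding formula, $\{a\in J\cap L:\varphi a\in L\}$ is a nonzero ideal of $L$. On it, $\varphi$ agrees with some $c\in C$. Then $\varphi-c$ has nonzero kernel, so $\varphi=c$ by primeness.

Now induct on $s$; the case $s=0$ follows by taking $\rho=1$. Let $\mathfrak r$ be the right ideal annihilating $y_0,\dots,y_{s-2}$. The map $y_{s-1}\rho\mapsto y_s\rho$, for $\rho\in\mathfrak r$, is well defined. It is therefore multiplication by some $c\in C$. So $\mathfrak r$ annihilates $y_s-cy_{s-1}$, and induction applies. ∎

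**Lemma 4.4.** *The operators $\operatorname{ad}x$ on $Q$, for $x\in Q_0$, are algebraic over $C$ of bounded degree.*

*Proof.* Take $r$ from Lemma 3.1 for $\psi=\delta$. By Proposition 2.1, there is a single nonzero homogeneous polynomial $q=\sum c_\gamma t^\gamma$, of degree $s$ say, such that
$$\sum_\gamma c_\gamma\,\delta(y_1x^{\gamma_1}u_1,\dots,y_nx^{\gamma_n}u_n)=0\tag{4.1}$$
for all even $x$, all homogeneous $y_i$, and all words $u_i$ of total length at most $r$. Apply Lemma 3.2 to $\theta=\sum c_\gamma\, y_1x^{\gamma_1}\otimes\dots\otimes y_nx^{\gamma_n}$. Since $Q$ is prime, (4.1) holds for words of every length.

Let $y$ be homogeneous, and let a homogeneous $\rho\in U(Q)$ annihilate $y,yx,\dots,yx^{s-1}$. Fix $\alpha$ with $c_\alpha\ne0$. In (4.1) put $y_i=yx^{s-\alpha_i}$ and $u_i=\rho\rho_i$, with the $\rho_i$ arbitrary words.

If $\gamma\neq\alpha$, then some $\gamma_i<\alpha_i$, and the corresponding term vanishes. The remaining term shows that $\operatorname{id}(yx^s\rho)$ is soluble. Hence $yx^s\rho=0$.

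By Lemma 4.3, $yx^s\in\sum_{i<s}Cyx^i$. Thus $\operatorname{ad}x$ has a minimal polynomial of degree at most $s$ on each of $Q_0$ and $Q_1$. ∎

## 5. Proof of Theorem C

Suppose $\mathfrak V$ is not soluble. Take $Q$ from Section 4 and extend scalars to the algebraic closure $K$ of $C$. Algebraicity of bounded degree is a polynomial condition, so it is preserved. We obtain a nonsoluble $K$-superalgebra in $\mathfrak V$, again called $Q$, on which every element of $\mathfrak g=Q_0$ acts algebraically, of degree at most $s$ say.

**The action of $\mathfrak g$ is triangular.** By (Z1), $\mathfrak g$ is locally finite-dimensional. Its finite-dimensional subalgebras are soluble, since $\mathfrak{sl}_2\notin\mathfrak V$. Each of them acts locally finitely on $Q$, by the Poincaré–Birkhoff–Witt theorem. Lie's theorem now gives $Qx^s=0$ for all $x\in\mathfrak g'$.

The semidirect product of $\mathfrak g'$ with the vector space $Q$ is therefore $2s$-Engel. By (Z2), $\mathfrak g'$ acts nilpotently on $Q$. So $Q$ has a finite $\mathfrak g$-invariant filtration on whose factors $\mathfrak g$ acts by commuting operators.

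Split each factor into the generalized eigenspaces of an element of $\mathfrak g$ that has the largest possible number of eigenvalues on that factor. On each summand, every $x\in\mathfrak g$ has a single eigenvalue $\lambda(x)$; otherwise a generic linear combination would have more eigenvalues. The function $\lambda$ is linear, and $(x-\lambda(x))^s=0$ on the summand. By polarization, every product of $s$ operators of the form $x-\lambda(x)$ is zero there.

Hence $Q$ has a finite filtration on whose factors $\mathfrak g$ acts by characters $\lambda_1,\dots,\lambda_l$. Every $\mathfrak g$-subquotient of $Q$ inherits such a filtration.

**A perfect ideal.** Put $h=(\lambda_1,\dots,\lambda_l):\mathfrak g\to K^l$. Replacing $Q$ by a term of its derived series, we may assume that $h(\mathfrak g\cap Q^{(j)})=h(\mathfrak g)$ for all $j$. Choose $x\in\mathfrak g$ on which no nonzero $\lambda_i$ vanishes. Let $Q^*$ be the sum of the generalized eigenspaces of $x$ with nonzero eigenvalues. The subalgebra $J$ generated by $Q^*$ is an ideal.

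On $\bar Q=Q/J$ the element $x$ is nilpotent, so $\mathfrak g$ acts nilpotently. The odd part of $\bar Q^{(j)}$ lies in $\bar Q_1\mathfrak g^{\,j}$, and $\mathfrak g$ is soluble. Hence $\bar Q$ is soluble.

It follows that $J_0$ contains an element $x'$ with $h(x')=h(x)$. Since $x'$ acts trivially on $J/[J,J]$, the element $x$ acts nilpotently there. But this quotient is an image of $Q^*$. Therefore $J=[J,J]$.

**The contradiction.** We finish in the manner of Kac's solubility criterion for Lie superalgebras [Ka]. We have $J_1\neq0$, since otherwise $Q$ would be soluble. By triangularity, there are a nonzero functional $\xi$ on $J_1$ and a character $\lambda$ of $\mathfrak g$ such that
$$\xi([u,z])=\lambda(z)\xi(u)\qquad(u\in J_1,\ z\in\mathfrak g).$$
The identity $[u,[u,u]]=0$ gives $\lambda([u,u])\xi(u)=0$ for all $u\in J_1$. So the quadratic form $\lambda([u,u])$ is zero. Thus $\lambda$ vanishes on $[J_0,J_0]+[J_1,J_1]=J_0$. Then $\xi$ vanishes on $[J_1,J_0]=J_1$, a contradiction. ∎

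## 6. Proof of Theorem B

For a word $w(g_1,\dots,g_m)$, let $\mathfrak V_w$ be the variety defined by all multihomogeneous components of the Lie series
$$\ell_w=\log w(e^{x_1},\dots,e^{x_m}).$$
If a finitely generated torsion-free nilpotent group satisfies $w=1$, then so does its Mal'cev completion, by Zariski density. Its Lie algebra therefore lies in $\mathfrak V_w$. So it suffices to prove that $\mathfrak V_w$ is soluble whenever $w\ne1$.

First, $\mathfrak{sl}_2(\mathbb Q)\notin\mathfrak V_w$. Otherwise $w$ would be a law of $\exp\mathfrak{sl}_2(T\mathbb Q[[T]])$. This group contains
$$\begin{pmatrix}1&T\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\T&1\end{pmatrix},$$
which generate a free group of rank two, as one sees by putting $T=2$.

We induct on the length of the reduced word $w$. If some exponent sum is nonzero, then $\mathfrak V_w$ is trivial. Otherwise, suppose that $g_1$ occurs in $w$. Rewrite $w$ as a word $w'$ in the conjugates $g_{j,i}=g_1^{-i}g_jg_1^i$, where $j\ge2$. The word $w'$ is nontrivial and shorter than $w$, so $\mathfrak V_{w'}$ satisfies $\delta_k=0$ for some $k$. With $D=\operatorname{ad}x_1$, the series $\ell_w$ is obtained from $\ell_{w'}$ by substituting $x_{j,i}=x_je^{iD}$.

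Fix variables $z_1,\dots,z_r$ and indices $j_1,\dots,j_r\ge2$. For $\mathbf i\in\mathbb Z^r$, let $f_{\mathbf i}$ be the part of $\ell_{w'}$ that is multilinear in $z_1,\dots,z_r$ after the substitution
$$x_{j,i}=\sum_{l:\ (j_l,i_l)=(j,i)}z_l .$$
Only finitely many $f_{\mathbf i}$ are nonzero. As all the data vary, these polynomials define $\mathfrak V_{w'}$.

In $\ell_w$, put $x_j=\sum_{l:\,j_l=j}z_l$ for $j\ge2$. Taking the part multilinear in the $z_l$ and of degree $a$ in $x_1$ gives
$$\sum_{\mathbf i}f_{\mathbf i}\,(\mathbf i\cdot t)^a\in I(\mathfrak V_w)\qquad(a\ge0).$$
Vandermonde elimination now gives, for each $\mathbf i$,
$$f_{\mathbf i}\prod_{\mathbf i'\neq\mathbf i,\ f_{\mathbf i'}\ne0}\big((\mathbf i-\mathbf i')\cdot t\big)\in I(\mathfrak V_w).$$

The elements that have a split multiple in $I(\mathfrak V_w)$ form a T-ideal. We have shown that it contains the defining identities of $\mathfrak V_{w'}$. So it contains $\delta_k$, and Theorem C shows that $\mathfrak V_w$ is soluble. ∎

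## 7. Soluble groups with divisible derived factors

Fix $1\neq w\in F$, where $F$ is free of rank $m$, and put $k=k(w)$. Let $\mathcal D$ be the class of soluble groups $G$ that satisfy $w=1$ and have all factors $G^{(i)}/G^{(i+1)}$ divisible. This class is closed under quotients and derived subgroups.

**Theorem 7.1.** *The groups in $\mathcal D$ have bounded derived length.*

We induct on word length, keeping track of point stabilizers as in [Ab, LP]. The induction alternates between subgroups and modules.

Let $W_\ell$ be the set of conjugates in $F$ of nontrivial words of length at most $\ell$. Let $R_\ell$ be the set of elements of $\mathbb QF$ of the form $1+\sum_{v\in W_\ell}c_vv$.

For a finite set $\Phi\subseteq R_\ell$, call a right $\mathbb QG$-module $V$ *$\Phi$-covered* if it is spanned by a $G$-invariant set $X$ with the following property: for every $\chi\in X$ and $\mathbf g\in G^m$, there is $f\in\Phi$ with $\chi f(\mathbf g)=0$.

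Consider the following two assertions.

* **$(P_\ell)$** There is $d$ such that the following holds for all $G\in\mathcal D$, all $S\le G$ and all finite $\Sigma\subseteq W_\ell$. If for each $\mathbf g\in G^m$ some $v\in\Sigma$ has $v(\mathbf g)\in S$, then $G^{(d)}\le S$.
* **$(M_\ell)$** There is $d$ such that, for all $G\in\mathcal D$ and all finite $\Phi\subseteq R_\ell$, the group $G^{(d)}$ acts trivially on every $\Phi$-covered module.

Assertion $(M_0)$ holds because such modules are zero. We prove $(M_\ell)\Rightarrow(P_{\ell+1})$ and $(P_\ell)\Rightarrow(M_\ell)$. Theorem 7.1 is then $(P_{|w|})$ with $S=1$ and $\Sigma=\{w\}$.

### From modules to subgroups

**Lemma 7.2.** *$(M_\ell)$ implies $(P_{\ell+1})$.*

*Proof.* Take $d$ from $(M_\ell)$. Let $G,S,\Sigma$ satisfy the hypothesis of $(P_{\ell+1})$, and put $N=G^{(d)}$.

*Step 1: if $M$ is a divisible abelian normal subgroup of $G$, then $[M,N]\le S$.*

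Fix $\mathbf g$. For $v\in\Sigma$, the map $\mathbf a\mapsto v(\mathbf g)^{-1}v(\mathbf{ga})$ is a homomorphism $M^m\to M$. So $\{\mathbf a:v(\mathbf{ga})\in S\}$ is empty or a coset. These finitely many sets cover $M^m$. By B. H. Neumann's covering lemma and divisibility, one of them is all of $M^m$.

For this $v$, write $v=c^{-1}v_0c$ with $v_0=x_1\cdots x_L$ cyclically reduced, where $L\le\ell+1$. The set $\mathbf gM^m$ is invariant under conjugation by $M$, and $c$ is constant on it modulo $M$. Hence
$$v_0(\mathbf{ga})^{c(\mathbf g)}\in S\qquad\text{for all }\mathbf a\in M^m .$$

Choose a generator $g_j$ occurring in $v_0$, and put $s_i=x_{i+1}\cdots x_L$. Replacing the $j$th entry of $\mathbf g$ by its product with $a\in M$ multiplies $v_0(\mathbf g)$ by $a^{\partial(\mathbf g)}$, where $\partial$ is the Fox derivative
$$\partial=\sum_{x_i=g_j}s_i-\sum_{x_i=g_j^{-1}}s_{i-1}.$$
Thus $a^{(\partial c)(\mathbf g)}\in M\cap S$ for all $a\in M$.

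The suffixes occurring in $\partial$ are distinct. They do not include both $s_0$ and $s_L$, because $v_0$ is cyclically reduced. So the quotient of any two of them lies in $W_\ell$. Invert each group element in $\partial c$, and multiply on the right by a suitable element of $\pm F$. The result is an element $f_v\in R_\ell$, which can be chosen independently of $\mathbf g$.

Let $G$ act on $\hat M=\operatorname{Hom}(M,\mathbb Q/\mathbb Z)$ by $(\chi g)(a)=\chi(a^{g^{-1}})$. We have shown that $\chi f_v(\mathbf g)=0$ whenever $\chi$ is trivial on $M\cap S$. The same argument applies to the conjugates of $S$. So the translates of these characters span a $\{f_v:v\in\Sigma\}$-covered submodule of $\hat M\otimes\mathbb Q$.

The group $\hat M$ is torsion-free, because $M$ is divisible. By $(M_\ell)$, the subgroup $N$ therefore fixes every character that is trivial on $M\cap S$. Hence $[M,N]\le S$.

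*Step 2.* Applying Step 1 in $G/H'$ gives
$$[H,N]\le SH'\qquad\text{whenever } H\trianglelefteq G\text{ and }H/H'\text{ is divisible}.\tag{7.1}$$

Put $T=[N',N]$. The group $T/N''$ is a sum of homomorphic images of $N'/N''$, and $N''T'/T'$ is a quotient of $N''/N'''$. So $T/T'$ is divisible. By the three subgroup lemma, $N''\le[T,N]$. Two applications of (7.1) now give
$$T\le SN''\le ST' .$$

Suppose $T\le SN^{(j)}$ for some $j\ge2$. Then $T\le(S\cap N)N^{(j)}$, and (7.1) gives
$$T'\le S[N^{(j)},N]\le SN^{(j+1)}.$$
Hence $T\le SN^{(j+1)}$. Since $N$ is soluble, $T\le S$. Thus $G^{(d+2)}\le S$. ∎

### From subgroups to modules

Fix a finite $\Phi\subseteq R_\ell$, and let $\Sigma\subseteq W_\ell$ be the set of nontrivial words occurring in it. A subgroup $U$ *acts nilpotently* on $V$ if some power of its augmentation ideal $\omega(U)$ annihilates $V$.

Call $U\trianglelefteq G$ *removable* if, for every finitely generated $G_0\le G$ and every finite $E\subseteq U\cap G_0$, the group $\langle E^{G_0}\rangle$ acts nilpotently on $V$.

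**Lemma 7.3.** *Let $V$ be $\Phi$-covered and let $U\trianglelefteq G$ be removable. There is a $\Phi$-covered $G$-module $V'$ on which $U$ and the kernel of $V$ act trivially. Moreover, every finitely generated subgroup that acts non-nilpotently on $V$ also does so on $V'$.*

*Proof.* Given $(G_0,E)$, put $U_0=\langle E^{G_0}\rangle$ and $V_i=V\omega(U_0)^i$. The finite sum $\bigoplus V_i/V_{i+1}$ is a $G_0$-module. It is spanned by the invariant set of classes of the elements
$$\chi'=\chi(a_1-1)\cdots(a_i-1)\qquad(\chi\in X,\ a_l\in U_0).$$

Given $\mathbf g\in G_0^m$, colour $\mathbf n\in\mathbb Z^i$ by an $f\in\Phi$ with $\chi a_1^{n_1}\cdots a_i^{n_i}f(\mathbf g)=0$. By (G), there is a monochromatic cube $\mathbf n+\mu\{0,1\}^i$. The alternating sum over this cube gives $\mu^i\chi'f(\mathbf g)\in V_{i+1}$. So this $G_0$-module is $\Phi$-covered.

Take the ultraproduct of these modules over the directed set of pairs $(G_0,E)$, using an ultrafilter that contains all tails. Let $V'$ be spanned by the ultraproduct of the spanning sets. It is a $G$-module, and it is $\Phi$-covered because $\Phi$ is finite. Both $U$ and the kernel of $V$ act trivially on it.

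If $\langle z_1,\dots,z_t\rangle\le G_0$ acts non-nilpotently on $V$, then it does so on $\bigoplus V_i/V_{i+1}$. For each $c$ there are only finitely many products of $c$ factors $z_l-1$. One of them is therefore nonzero on $V'$. ∎

The next lemma is a form of Dedekind's independence of characters.

**Lemma 7.4.** *Let $V$ be a $\Phi$-covered $G$-module, and let $\mathbf g\in G^m$. Write $v$ for $v(\mathbf g)$.*

*(a) If $B\trianglelefteq G$ is abelian and divisible, then $\prod_{v\in\Sigma}([a_v,v]-1)$ annihilates $V$ for all $a_v\in B$.*

*(b) If $H\trianglelefteq G$, $H'$ is central in $G$, and $H/H'$ is divisible, then $\prod_{v\in\Sigma}([a_v,v,b_v]-1)$ is nilpotent on $V$ for all $a_v,b_v\in H$.*

*Proof.* Write $f$ for $f(\mathbf g)$.

(a) Define operators on $\mathbb QG$ by $T_v(r)=a_v^{-1}ra_v^{\,v}-r$. Each $T_v$ preserves every subspace $\mathbb QB\,u$ with $u\in G$. It annihilates $\mathbb QB\,v$, and it multiplies $\mathbb QB$ by $[a_v,v]-1$. Applying all the $T_v$ to any $f\in\Phi$ gives
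$$\prod_v([a_v,v]-1)\in\sum_{\mathbf i\in\{0,-1\}^\Sigma}h(\mathbf i)\,f\,\mathbb QG,\qquad\text{where } h(\mathbf i)=\prod_va_v^{i_v}.$$

Fix $\chi\in X$, and colour $\mathbf n\in\mathbb Z^\Sigma$ by an $f$ with $\chi h(\mathbf n)f=0$. Apply (G), and use the displayed inclusion with $a_v^\mu$ in place of $a_v$. We obtain
$$\chi\prod_v([a_v,v]^\mu-1)=0$$
for some $\mu\le\mu_0$, where $\mu_0$ depends only on $\Phi$. Hence $\prod_v([a_v^{\mu_0!},v]-1)$ annihilates $V$. Divisibility finishes the proof.

(b) Put $\zeta_v=[a_v,v,b_v]$. For $z\in H'$ define
$$T_{v,z}(r)=a_v^{-1}ra_v^{\,v}-zr,\qquad C_{v,z}(r)=b_v^{-1}rb_v-zr .$$
We apply these operators term by term to expressions $r_1+\sum_v r_vv$ with coefficients in $\mathbb QH$, starting from $f$. Each operator preserves every $\mathbb QH\,u$ and at most doubles the number of terms.

Suppose that $r_1\in\mathbb QH'$ and that $r_v$ has $\tau$ terms. For $h\in H$ we have
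$$T_{v,z}(hv)=([h,a_v]-z)hv .$$
So a suitable product of $\tau$ operators $T_{v,z}$ annihilates $r_vv$. This product turns $r_1$ into a polynomial in $c=[a_v,v]$ over $\mathbb QH'$, of degree at most $\tau$. The constant term is $r_1$ times an element of $\pm H'$.

Next apply $C_{v,\zeta_v^i}$ for $i=1,\dots,\tau$. Since $C_{v,z}(c^i)=(\zeta_v^i-z)c^i$, this removes the nonconstant terms. It multiplies the constant term by $\prod_{i=1}^{\tau}(1-\zeta_v^i)$.

Do this for each $v$ in turn. The total number of operators is bounded by some $n_0$ depending only on $|\Sigma|$. Consequently
$$\prod_v\prod_{i=1}^{n_0}(1-\zeta_v^i)\in\sum_{\mathbf i\in\{-n_0,\dots,n_0\}^{2|\Sigma|}}h(\mathbf i)\,f\,\mathbb QG,$$
where now $h(\mathbf i)=\prod_va_v^{i_v}b_v^{j_v}$ in a fixed order. Reordering the factors introduces only central elements.

Apply (G) as in (a), using $a_v^\mu$ and $b_v^\mu$. Each $\chi\in X$ is annihilated by $\prod_{v,i}(1-\zeta_v^{\mu^2i})$ for some $\mu\le\mu_0$. With $M=(\mu_0!)^2n_0!$, it follows that $\prod_v(1-\zeta_v^M)^{n_0}$ annihilates $V$. Finally, $\zeta_v^M=[a_v,v,b_v^M]$ and $H/H'$ is divisible. ∎

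**Lemma 7.5.** *Assume $(P_\ell)$, with constant $d$. Let $G\in\mathcal D$, let $V$ be $\Phi$-covered, and put $N=G^{(d)}$.*

*(a) If $B\le N$ is as in Lemma 7.4(a), then $[B,N]$ is removable in $N$.*

*(b) If $H\le N$ is as in Lemma 7.4(b), then $[H,N,H]$ is removable in $N$.*

*Proof.* (a) Work in the commutative image of $\mathbb QB$ in $\operatorname{End}V$. For $g\in G$, let $I_g$ be the ideal generated by all $[a,g]-1$ with $a\in B$. Then $I_{gh}\subseteq I_g+I_h$ and $I_{g^{-1}}=I_g$.

Suppose that $I_{g_0}$ is not nilpotent. Choose a maximal family $\mathcal P$ of ideals that contains $0$, is closed under finite sums and subideals, and contains no power of $I_{g_0}$. By maximality, $IJ\in\mathcal P$ implies $I\in\mathcal P$ or $J\in\mathcal P$.

The set $S=\{g:I_g\in\mathcal P\}$ is a subgroup. By Lemma 7.4(a), $\prod_vI_{v(\mathbf g)}=0$ for every $\mathbf g$, so some $v(\mathbf g)$ lies in $S$. By $(P_\ell)$, $N\le S$. Therefore $g_0\notin N$.

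Thus $I_g$ is nilpotent for every $g\in N$. It follows that $[B,N_0]$ acts nilpotently for every finitely generated $N_0\le N$. This proves (a).

(b) Let $\mathfrak p$ be a prime ideal of the image of $\mathbb QH'$ in $\operatorname{End}V$. The set
$$S=\{g:[a,g,b]-1\in\mathfrak p\text{ for all }a,b\in H\}$$
is a subgroup. By Lemma 7.4(b), it satisfies the hypothesis of $(P_\ell)$. So it contains $N$. Hence, for $g\in N$, the element $[a,g,b]-1$ lies in every prime ideal and is nilpotent. The elements $[a,g,b]$ are central and generate $[H,N,H]$. This proves (b). ∎

**Lemma 7.6.** *$(P_\ell)$ implies $(M_\ell)$.*

*Proof.* Let $d$ be the constant in $(P_\ell)$. Suppose $G\in\mathcal D$ acts faithfully on a $\Phi$-covered module and has derived length
$$K\ge3(k+1)d+k+3 .$$
A group acting faithfully and nilpotently on a rational vector space is torsion-free nilpotent. Since $G^{(K-k-1)}$ has derived length $k+1$, Theorem B gives a finitely generated subgroup $Z\le G^{(K-k-1)}$ that acts non-nilpotently.

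Call $(i,j)$ *attainable* if there is a $\Phi$-covered $G^{(i)}$-module on which $G^{(j)}$ acts trivially and $Z$ acts non-nilpotently. The pair $(0,K)$ is attainable.

We claim that if $(i,j+1)$ is attainable and $i+3d+2\le K-k-1\le j$, then $(i+3d,j)$ is attainable. Put $G_t=G^{(i+td)}$ and $H=G^{(j-1)}$, so that $H\le G_3'$. We apply Lemmas 7.5 and 7.3 three times, each time to the image of the acting group.

1. The image of $H'$ is abelian and divisible. By part (a), we may pass to a $G_1$-module on which $[H',G_1]$ acts trivially.
2. The image of $H'$ is now central. By part (b), we may pass to a $G_2$-module on which $[H,G_2,H]$ also acts trivially.
3. The image of $B=[H,G_2]$ is now abelian. It is divisible, because $B/H'$ and $H'/H''$ are. By part (a), we may pass to a $G_3$-module on which $[B,G_3]$ acts trivially.

The three subgroup lemma gives
$$G^{(j)}=H'\le[H,G_3']\le[H,G_3,G_3]\le[B,G_3].$$
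Throughout, $Z$ continues to act non-nilpotently. This proves the claim.

After $k+1$ applications, the pair $(3(k+1)d,\,K-k-1)$ is attainable. This is impossible, since $Z\le G^{(K-k-1)}$. ∎

This completes the proof of Theorem 7.1.

## 8. Finite groups

**Lemma 8.1.** *If $G$ has a finite normal series whose factors are rational vector spaces, then all $G^{(i)}/G^{(i+1)}$ are divisible.*

*Proof.* Let $M$ be the last nontrivial term of the series. We have $H_q(M,\mathbb Z)=\bigwedge^qM$. By induction on the length of the series and the Lyndon–Hochschild–Serre spectral sequence, $H_i(G,\mathbb Z)$ is a rational vector space for every $i\ge1$. In particular, $G/G'$ is divisible.

The group $[M,G]$ is divisible. By the five-term exact sequence, $(M\cap G')/[M,G]$ is an image of $H_2(G/M,\mathbb Z)$. So $M\cap G'$ is a rational subspace of $M$. By induction, $G'$ again has a series of the given kind. Repeat the argument for $G'$. ∎

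*Proof of Theorem A.* Let $d=d(w)$ be the bound in Theorem 7.1. Suppose that for each $n\ge2$ there is a finite group $G_n$ of order coprime to $n!$ that satisfies $w=1$ and has $G_n^{(d)}\neq1$. By the Feit–Thompson theorem, $G_n$ is soluble. Passing to a quotient, we may assume that its derived length is exactly $d+1$.

Let $G$ be a nonprincipal ultraproduct of the $G_n$. It satisfies $w=1$ and has derived length $d+1$. The ultraproducts of the subgroups $G_n^{(i)}$ form a normal series whose factors are rational vector spaces. By Lemma 8.1, $G\in\mathcal D$. This contradicts the choice of $d$. ∎

*Proof of Corollary 1.* Put $d=d(w)$. When $2^d\le r-1$, the group $G^{(d)}$ is generated by the subgroups $C_G(a)^{(d)}$ with $1\ne a\in A$; see [AS], or [AdS, Proposition 4.2(2),(3)]. These subgroups are trivial by Theorem A. ∎

*Proof of Corollary 2.* The group $G$ satisfies the nontrivial law $w=[y,{}_nv]$, where $y$ is a new variable. Let $\pi$ be the set of primes not exceeding $p(w)$. By Theorem A, $G$ is soluble. By Gruenberg's theorem [Ro, 12.3.3], the left Engel elements of a soluble group lie in its Hirsch–Plotkin radical. So $v(G)$ is locally nilpotent. ∎

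*Proof of Corollary 3.* For odd $p$, the $p$-length of a finite $p$-soluble group is at most the derived length of a Sylow $p$-subgroup [HH, Theorem A]. That derived length is at most $d(w)$ by our Theorem A. ∎
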